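# Nash's embedding theorem below the free dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Put $s_n=n(n+1)/2$. We prove that every closed smooth Riemannian manifold of dimension $n\ge3$ has a $C^\infty$ isometric embedding in $\mathbb R^{s_n+r+2}$, where $r\le n-1$ is the geometric dimension of its stable normal bundle. For $n\ge48$, and for all tori, one dimension less suffices. This improves Günther's bound $\max(s_n+2n,\,s_n+n+5)$ for every $n\ge 3$. For stably parallelizable manifolds, such as spheres, the new bound exceeds the lower bound $s_n$ by two, and by one if $n\ge48$.

## 1. Introduction

Smooth means $C^\infty$. For a closed $n$-manifold $M$, let $Q(M)$ be the least $q$ such that every smooth Riemannian metric on $M$ is induced by a smooth embedding $M\to\mathbb R^q$. Determining this dimension is a basic problem left open by Nash's theorem; see [Gr17].

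### Previous results

Gromov and Rokhlin [GR] proved $Q(M)\ge s_n$. Nash [Na56] proved $Q(M)\le n(3n+11)/2$, Gromov [Gr86] lowered this to $s_n+2n+3$, and Günther [Gü] obtained
$$Q(M)\le\max(s_n+2n,\ s_n+n+5).$$
To my knowledge this is the best bound known for general $n$; see [Gr22] for improvements in special cases. These bounds come from the theory of free maps, which exist only if $q\ge s_n+n$.

Three kinds of results are known below that dimension.

- De Leo [DL] realizes small perturbations of suitable induced metrics when $q\ge s_n+n-\sqrt{n/2}+1/2$.
- Closed surfaces, which embed isometrically in $\mathbb R^5$ [Gr86], were recently shown to immerse isometrically in $\mathbb R^4$ [OAI].
- There are *local* embeddings in $\mathbb R^{s_n}$. See [NM, CCSWY] for $n=3$ and nonzero curvature, Long [Lo] for $n=4$, and the preprint of Yang and Wang [YW], cited in [Lo], for $n\ge5$.

### New results

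Let $r(M)$ be the least rank of a vector bundle $E_0$ such that $TM\oplus E_0$ is stably trivial.

**Theorem 1.** *Let $(M,g)$ be a closed smooth Riemannian $n$-manifold. It has a smooth isometric embedding in $\mathbb R^q$ in each of the following cases:*

- *(A) $n\ge3$ and $q=s_n+r(M)+2$;*
- *(B) $n\ge48$ and $q=s_n+r(M)+1$;*
- *(C) $M$ is diffeomorphic to $\mathbb T^n$, $n\ge2$, and $q=s_n+1$.*

*If $n\ge3$, every smooth strictly short map $M\to\mathbb R^q$ is a uniform limit of such embeddings.*

By Cohen's theorem [Co], $M$ immerses in $\mathbb R^{2n-d_2(n)}$, where $d_2(n)\ge1$ is the number of ones in the binary expansion of $n$. Hence $r(M)\le n-d_2(n)$.

**Corollary 2.** *Every closed manifold of dimension $n\ge3$ satisfies $Q(M)\le s_n+n+2-d_2(n)$. If $M$ is stably parallelizable, then $s_n\le Q(M)\le s_n+2$. Both upper bounds drop by one if $n\ge48$.*

| $n$ | lower bound | Günther | all $M$ (new) | spheres (new) | tori (new) |
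|---|---|---|---|---|---|
| 3 | 6 | 14 | 9 | 8 | 7 |
| 4 | 10 | 19 | 15 | 12 | 11 |
| 100 | 5050 | 5250 | 5148 | 5051 | 5051 |

I do not decide whether the term $r(M)$ is needed, or whether $s_n$ itself can suffice globally.

### Method

We describe the linearized equation in the language of Chen, Clelland, Slemrod, Wang and Yang [CCSWY]. Following [BGY], they reduce the linearized embedding equation to a tangential system governed by the annihilator of the second fundamental form. They then *design* the approximate embedding, within the freedom left by the Gauss and Codazzi equations, so that this system satisfies a pointwise algebraic condition. That condition gives solvability whatever the type of the system.

Their condition, strong symmetric positivity, requires a symmetrization that generically fails for $n\ge4$. We work globally, with a different condition on the annihilator, which we call regularity.

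Section 2 shows that a regular, almost isometric immersion in $\mathbb R^q$, $q>s_n$, can be made exactly isometric. The permitted error is measured in $C^0$ and is independent of scale. The scheme extends to all dimensions the small-oscillation correction used for surfaces in [OAI]. It uses Nash's rank-one decomposition [Na54] and Källén's absorption of errors [Kä].

Sections 3 and 4 contain the main new construction: compact families of exactly flat, regular models that use only one or two more normal directions than regularity requires. They are chains of Nash twists in which each twist reuses a coordinate of the previous one. In case (B) the chain contains a feedback loop.

Section 5 places these models, at a very small scale, on a Nash–Kuiper approximation. The models supply regularity, and the Nash–Kuiper map supplies $C^0$ accuracy. Small flat tori are used in a related way in [Gr22].

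**Notation.** We write $s=s_{n-1}=s_n-n$ and $\xi\odot v=\frac12(\xi\otimes v+v\otimes\xi)$. The metric induced by $y$ is $dy^2$, and its second fundamental form is $\mathrm{II}_y:S^2TM\to N$.

## 2. A correction theorem that is uniform in the scale

Let $y$ be an immersion. A covector $\xi\ne0$ at $x$ is **good** if $\mathrm{II}_y$ is injective on $S^2(\ker\xi)$. In the language of [CCSWY], no nonzero element $\sigma$ of the annihilator $\mathrm{II}^\perp$ satisfies $\sigma\xi=0$. By duality, $\xi$ is good exactly when
$$T_x^*M\oplus N_x\to S^2T_x^*M,\qquad (v,z)\mapsto \xi\odot v+z\cdot \mathrm{II}_y \tag{1}$$
is onto. So if one covector at $x$ is good, then all covectors outside a proper algebraic set are good. In that case we call $y$ **regular** at $x$.

Fix $(M,g)$ and a finite atlas. For $\mu\ge1$ put $G=\mu^2g$ and dilate the charts by $\mu$. In the dilated charts, the coefficients of $G$ and $G^{-1}$, the differentials of the transition maps, and a fixed partition of unity have bounds of every order independent of $\mu$. In this section $\nabla$, lengths, and the $C^k$ norms $\|\cdot\|_k$ refer to $G$.

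Call $y$ **$\Lambda$-regular** if at every point there is a tangent hyperplane $P$ with $|\mathrm{II}_y(\sigma)|\ge|\sigma|/\Lambda$ for all $\sigma\in S^2P$.

**Theorem 3.** *Let $n\ge2$, $q\ge s_n+1$, $\Lambda\ge1$ and $0<\varepsilon<1$. There is $\gamma>0$, independent of $\mu$, with the following property. If $y:M\to\mathbb R^q$ is a smooth $\Lambda$-regular immersion with*
$$\|dy\|_{1200}\le\Lambda,\qquad \|G-dy^2\|_0\le\gamma,$$
*then there are $t\in(1-\varepsilon,1)$ and a smooth map $\tilde y$ with $d\tilde y^2=G$ and $\|\tilde y-ty\|_1\le\varepsilon$.*

We always take $\gamma\le1/2$. Constants in this section may depend on $(M,g)$, $q$ and $\Lambda$, but never on $\mu$ or $y$.

### 2.1. Phases

**Lemma 4.** *There are a constant $c_0>0$ and finitely many balls $B_i$, with bounded overlap, carrying functions $\chi_i\in C_c^\infty(B_i)$, functions $\omega_i$, fields $l_i$ of linear functionals on $S^2T^*M$, and unit vectors $e_i\in\mathbb R^q$, with the following properties.*

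1. *Each $C^k$ norm of $\chi_i$, $d\omega_i$ and $l_i$ is bounded by a constant.*
2. *Every symmetric tensor $h$ equals $\sum\chi_i^2\,l_i(h)\,d\omega_i^2$. If $\|h-G\|_0\le c_0$, then $l_i(h)\ge c_0$.*
3. *Let $\|du-dy\|_1\le c_0$. Let $\Psi$ be $\omega_i$ or $2\omega_i$ on $B_i$, or $\omega_i\pm\omega_j$ on $B_i\cap B_j$ with $i\ne j$. Then $u$ is an immersion with $du^2\ge G/4$, $|d\Psi|\ge c_0$, and $|\mathrm{II}_u(\sigma)|\ge c_0|\sigma|$ on $S^2(\ker d\Psi)$.*
4. *For such $u$, the orthogonal projection of $e_i$ to*
$$N_i(u)=\{z\text{ normal to }u:\ z\cdot\mathrm{II}_u=0\text{ on }\ker d\omega_i\}$$
*has length at least $1/2$ on $B_i$.*

*Proof.* In the dilated charts, the values of $(G,dy,\nabla dy)$ lie in a fixed compact set of regular data.

For each datum choose $s_n$ good covectors whose squares form a basis in which $G$ has positive coordinates. To do so, start with the edges of a regular simplex and perturb them. For each of these covectors choose a unit vector in the space described in (4), which has dimension $q-n-s\ge1$.

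Goodness, positivity and the bound in (4) persist under small changes of the datum and the covectors. By compactness, finitely many choices suffice and all margins are uniform.

The data vary by at most $C\varrho$ on a ball of radius $\varrho$. Cover $M$ with bounded overlap by coordinate balls of a small fixed radius, and take a partition of unity by squares with uniform bounds. List each ball $s_n$ times. Let the $\omega_i$ be the coordinate-linear functions given by the covectors chosen at its centre, and let the $l_i$ be the coordinates in the basis $d\omega_i^2$. This gives everything except (3) for $\omega_i\pm\omega_j$.

Colour the indices with a bounded number of colours $1,2,\dots$, so that distinct indices whose balls meet have different colours. Multiply $\omega_i$ by $A^{\mathrm{colour}(i)}$ and divide $l_i$ by the square of this factor. If the constant $A$ is large, the direction of $d\omega_i\pm d\omega_j$ lies within the margin of its dominant term. Finally decrease $c_0$. ∎

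### 2.2. One step

Given $\ell\ge1$, write $f=O(X)$ if $\|f\|_k\le C_kX\ell^k$ for all $k\ge0$.

**Lemma 5.** *Fix an integer $N\ge1$. Suppose that $\|du-dy\|_1\le c_0$ and $\|h-G\|_0\le c_0/2$, and that $du$, $\nabla du$ and $h$ are $O(1)$. Let $\rho=\ell/\lambda$ be sufficiently small and let $0<\delta\le\lambda^{-2}$. Then there is a smooth $w:M\to\mathbb R^q$ with*
$$\|w\|_k\le C_k\delta^{1/2}\lambda^{k-1}\qquad(k\ge0),$$
$$\|d(u+w)^2-du^2-\delta h\|_0\le C(\delta^{1/2}\rho^N+\delta^{3/2}\lambda).$$
*The constants and the threshold for $\rho$ depend also on $N$ and on the constants in the hypotheses, but not on $\ell,\lambda,\delta$.*

*Proof.* **The linear equation.** Let $\mathcal Lw=2\,du\odot dw$. For a one-form $v$ and a normal field $z$,
$$\mathcal L(du(v^\sharp)+z)=2\operatorname{sym}\nabla^uv-2z\cdot\mathrm{II}_u,$$
where $\sharp$ and $\nabla^u$ refer to $du^2$. Complexify, and let $\Psi$ be a phase from Lemma 4(3). For $Z=(v,z)$ put $[Z]=\lambda^{-1}du(v^\sharp)+z$. Then
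$$\mathcal L(e^{\mathrm i\lambda\Psi}[Z])=e^{\mathrm i\lambda\Psi}(\mathfrak s+T)Z,$$
where
$$\mathfrak sZ=2\mathrm i\,d\Psi\odot v-2z\cdot\mathrm{II}_u,\qquad TZ=2\lambda^{-1}\operatorname{sym}\nabla^uv.$$

By (1) and Lemma 4(3), $\mathfrak s$ is uniformly surjective. Its right inverse $R=\mathfrak s^*(\mathfrak s\mathfrak s^*)^{-1}$ is therefore $O(1)$. The operator $T$ takes $O(X)$ to $O(\rho X)$. For $Z_0=O(X)$, a telescoping sum shows that
$$Z=\sum_{j=0}^{N-1}(-RT)^jZ_0\quad\text{satisfies}\quad(\mathfrak s+T)Z=\mathfrak sZ_0+O(\rho^NX). \tag{2}$$
This construction is linear and does not enlarge supports. We use it in two ways.

(i) Given $f=O(X)$, take $Z_0=Rf$. We obtain $[Z]=O(X)$ with
$$\mathcal L(e^{\mathrm i\lambda\Psi}[Z])=e^{\mathrm i\lambda\Psi}\big(f+O(\rho^NX)\big).$$

(ii) Let $z_i$ be the normalized projection of $e_i$ to $N_i(u)$. Then $z_i\cdot\mathrm{II}_u=d\omega_i\odot\beta_i$, where $z_i$ and $\beta_i$ are $O(1)$. For $a=O(X)$ supported in $B_i$, take $\Psi=\omega_i$ and $Z_0=a(-\mathrm i\beta_i,z_i)$, so that $\mathfrak sZ_0=0$. Then $P_ia=[Z]$ is linear in $a$, and
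$$P_ia=az_i+O(\rho X),\qquad \mathcal L(e^{\mathrm i\lambda\omega_i}P_ia)=e^{\mathrm i\lambda\omega_i}O(\rho^NX).$$

**The waves.** For real amplitudes $a_i=O(1)$ supported in $B_i$, put
$$w'=\sqrt{2\delta}\,\lambda^{-1}\sum_i\operatorname{Re}(e^{\mathrm i\lambda\omega_i}P_ia_i).$$
Then $\|\mathcal Lw'\|_0\le C\delta^{1/2}\rho^N$. Also $dw'=\sqrt{2\delta}\sum\operatorname{Re}(e^{\mathrm i\lambda\omega_i}b_i)$, where $b_i=\mathrm i\,a_iz_i\,d\omega_i+O(\rho)$ is linear in $a_i$. Therefore
$$(dw')^2=\delta\Big(\sum_i a_i^2\,d\omega_i^2+\rho\,\mathcal Q(a,a)\Big)+\sum_\Psi\operatorname{Re}(e^{\mathrm i\lambda\Psi}f_\Psi). \tag{3}$$
Here $\mathcal Q$ is a bilinear differential operator taking $O(X)\times O(X')$ to $O(XX')$. The last sum runs over the phases $2\omega_i$ and $\omega_i\pm\omega_j$ with $i\neq j$. Each $f_\Psi$ is $O(\delta)$ and is compactly supported in the domain of $\Psi$.

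**The mean term.** Put $a_i(h')=\chi_i\sqrt{l_i(h')}$ and define
$$h_0=h,\qquad h_{p+1}=h-\rho\,\mathcal Q(a(h_p),a(h_p)).$$
If $\rho$ is small, induction on $p\le N$ gives
$$h_p=O(1),\qquad \|h_p-G\|_0\le c_0,\qquad h_{p+1}-h_p=O(\rho^{p+1}).$$
The induction uses that $h'-h''=O(X)$ implies $a(h')-a(h'')=O(X)$ for such tensors, since the square roots have arguments at least $c_0$. Choose $a=a(h_N)$. By Lemma 4(2), the bracket in (3) equals $h+h_N-h_{N+1}=h+O(\rho^{N+1})$.

**The oscillating terms.** Apply (i) to each $-f_\Psi$, take real parts, and add. This gives $w''$ with $\|w''\|_k\le C_k\delta\lambda^k$, such that $\mathcal Lw''$ cancels the last sum in (3) up to $C\delta\rho^N$.

Put $w=w'+w''$. The only terms of $d(u+w)^2-du^2$ not yet estimated are $2\,dw'\odot dw''+(dw'')^2$, which are at most $C(\delta^{3/2}\lambda+\delta^2\lambda^2)$. Both assertions now follow from $\delta^{1/2}\lambda\le1$. ∎

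### 2.3. Proof of Theorem 3

For an integer $p\ge40$, a *state of level $p$* is a smooth map $Y$ and a number $\delta\in(0,1)$ with
$$\|G-dY^2-\delta G\|_0\le\delta^{1.1},\qquad \|dY\|_{30p}\le\delta^{-28}. \tag{4}$$

**Claim.** There is $\bar\delta_p>0$ with the following property. If $(Y,\delta)$ is a state of level $p$ with $\delta\le\bar\delta_p$ and $\|dY-dy\|_1\le c_0/2$, then there is a state $(Y+w,\delta^{1.2})$ of level $p$ such that
$$\|dw\|_k\le C_{k,p}\,\delta^{1/2-1.1k/p}\quad(k\ge0),\qquad \|w\|_{\lfloor p/10\rfloor}\le\delta^{1/4}. \tag{5}$$

To prove the claim, put
$$K=30p,\qquad N=10p,\qquad \ell=\delta^{-1/p},\qquad\lambda=\delta^{-1.1/p}.$$
Then $\ell^{-K}=\delta^{30}$ and $\rho^N=\delta$.

Take a compactly supported smooth kernel of integral one whose moments of orders $1,\dots,K$ vanish. Let $S$ be convolution with this kernel at scale $1/\ell$ in each dilated chart, followed by patching with the partition of unity. The usual estimates hold uniformly in $\mu$:
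$$\|Sf\|_{a+k}\le C\ell^k\|f\|_a,\qquad \|f-Sf\|_a\le C\ell^{a-b}\|f\|_b\quad(a\le b\le K+1).$$
Since $S$ has bounded range and fixes constant maps, the estimates for $d(SY)$ and $Y-SY$ involve only norms of $dY$.

Let $D=G-dY^2$. Then $\|D\|_0\le C\delta$, and the interpolation inequality for products gives
$$\|D\|_K\le C(1+\|dY\|_0\|dY\|_K)\le C\delta^{-28}.$$
Set $u=SY$ and $h=\delta^{-1}SD-\delta^{0.2}G$. Then $du$, $\nabla du$ and $h$ are $O(1)$, and
$$\|D-SD\|_0\le C\delta^2,\qquad\|du-dY\|_1\le C\delta^{2-1/p},\qquad\|h-G\|_0\le C\delta^{0.1}.$$
So Lemma 5 applies when $\delta$ is small, and its $w$ satisfies (5).

The new error is
$$G-d(Y+w)^2-\delta^{1.2}G=(D-SD)-2\,d(Y-u)\odot dw-\big(d(u+w)^2-du^2-\delta h\big).$$
Its norm is at most $C\delta^{3/2-1.1/p}\le C\delta^{1.47}$. For small $\delta$ this is less than $\delta^{1.32}=(\delta^{1.2})^{1.1}$. Similarly,
$$\|d(Y+w)\|_K\le\delta^{-28}+C\delta^{-32.5}\le\delta^{-33.6}=(\delta^{1.2})^{-28}.$$
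This proves the claim.

Choose a small $\delta_0\le\bar\delta_{40}$ and put
$$\delta_{j+1}=\delta_j^{1.2},\qquad\gamma=\delta_0^{1.1},\qquad t=\sqrt{1-\delta_0},\qquad Y_0=ty.$$
Since $G-dY_0^2-\delta_0G=(1-\delta_0)(G-dy^2)$, the pair $(Y_0,\delta_0)$ is a state of level $40$. Apply the claim repeatedly, writing $Y_{j+1}=Y_j+w_j$. By (5), for small $\delta_0$ we always have $\|dY_j-dy\|_1\le c_0/2$ and $\|Y_j-ty\|_1\le\varepsilon$, whichever levels are used.

The level can be raised after finitely many steps. Indeed, suppose we stay at level $p$ from step $j_0$ on. Since $p\ge40$, (5) gives $\|dw_j\|_{30(p+1)}\le C\delta_j^{-33.4}$. Hence, for all large $j$,
$$\|dY_{j+1}\|_{30(p+1)}\le\|dY_{j_0}\|_{30(p+1)}+C'\delta_j^{-33.4}\le\delta_{j+1}^{-28},$$
and also $\delta_{j+1}\le\bar\delta_{p+1}$. At such a step we pass to level $p+1$.

Thus the levels tend to infinity. By (5), $\sum_j\|w_j\|_k<\infty$ for every $k$. The limit $\tilde y$ is smooth, and (4) gives $d\tilde y^2=G$. ∎

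## 3. Regular systems of covectors

Let $E=\mathbb R^n$, thought of as a cotangent space. For $\alpha=(\alpha_1,\dots,\alpha_m)\in E^m$ and $\kappa\in E\setminus0$, define
$$\mathsf M(\alpha,\kappa):\mathbb R^m\to S^2E/(\kappa\odot E),\qquad t\mapsto\sum t_j\alpha_j^2.$$
The target has dimension $s$. Put $\operatorname{rk}\alpha=\max_\kappa\operatorname{rank}\mathsf M(\alpha,\kappa)$. The maximum is attained on an open dense set of $\kappa$.

Call $\alpha$ **regular** if $\operatorname{rk}\alpha=s$. This means that the restrictions of the $\alpha_j^2$ to some tangent hyperplane span all quadratic forms on it. Regularity is an open condition. It is invariant under $GL(E)$ and under nonzero rescaling of each $\alpha_j$.

For a symmetric bilinear form $\sigma$ on $E$, write $\sigma\kappa=\sigma(\kappa,\cdot)$. The annihilator of the image of $\mathsf M(\alpha,\kappa)$ is
$$\Sigma(\alpha,\kappa)=\{\sigma:\ \sigma\kappa=0,\ \ \sigma(\alpha_j,\alpha_j)=0\text{ for all }j\}.$$

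In the rest of this section $n\ge3$. All sets are semialgebraic, and we use stratification and the fibre dimension formula [BCR]. The device of differentiating a family of kernels, used twice below, is familiar from the theory of locally linearly dependent operators [BŠ].

**Lemma 6.** *Fix $a<s$ vectors $\alpha_i$, $i\in I$, with linearly independent squares. Suppose they span a space $P_0$ of dimension $d_0<n$. Let $|J|=s-a$, and let $Z\subset E^J$ be the set of $(\alpha_j)_{j\in J}$ for which the $s$-tuple indexed by $I\cup J$ is irregular. Then*
$$\operatorname{codim}Z\ge n-e,\qquad e=\max\{a+1,\ a+d_0,\ s_{d_0}-d_0+1\}.$$
*In particular, $e=1$ if $I=\emptyset$, and $e\le11$ if $a\le6$ and $d_0\le5$.*

*Proof.* **Step 1. The tuples with linearly dependent squares have codimension at least $n-e$.**

A relation among the squares involves a nonempty set $J'\subset J$, say of size $p$. Let $P=P_0+\operatorname{span}(\alpha_j)_{j\in J'}$ and $d=\dim P$. We have
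$$\sum_{j\in J'}t_j\alpha_j^2\in S^2P_0,\qquad t_j\ne0. \tag{6}$$
These $\alpha_j$ are linearly dependent modulo $P_0$, so $u=p-d+d_0\ge1$.

For fixed $P$ and $t$, condition (6) consists of $s_d-s_{d_0}$ equations on $P^{J'}$. Their differentials are independent at the tuples in question, because $S^2P_0+\sum_{J'}\alpha_j\odot P=S^2P$. The space $P$ depends on $(d-d_0)(n-d)$ parameters, and $t$ up to scale depends on $p-1$. So the codimension is at least
$$u(n-d)-p+1+s_d-s_{d_0}.$$
If $d=n$, this is at least $n+1-(s_{d_0}-d_0)$, since $p\le s-d_0$. If $d<n$, substitute $p=u+d-d_0$ and use $u\ge1$. This gives the lower bound $n+(s_d-2d)-(s_{d_0}-d_0)$, and $s_d-2d\ge-1$.

**Step 2. Fix $\kappa\ne0$. The tuples for which some nonzero $\sigma\in\Sigma(\alpha,\kappa)$ has $\sigma\alpha_j=0$ for some $j\in J$ have codimension at least $n-1-a$.**

The condition $\alpha_j\in\mathbb R\kappa$ has codimension $n-1$. For any other $\alpha_j$, the form $\sigma$ ranges over a projective space of dimension $s_{n-2}-1$. Each of the other $s-a-1$ variable vectors lies on its zero set. The codimension is therefore at least $(s-a-1)-(s_{n-2}-1)=n-1-a$.

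**Step 3.** Suppose that $\operatorname{codim}Z<n-e$. Let $Z'$ be a smooth stratum of $Z$ of top dimension. Let $\Omega\subset Z'\times(E\setminus0)$ be the open set on which $\mathsf M$ has its largest rank. This rank is less than $s$. By Steps 1 and 2 we can choose $(\alpha,\kappa)\in\Omega$ such that:

- (a) the $s$ squares $\alpha_j^2$ are linearly independent;
- (b) $\sigma\alpha_j\ne0$ for all $j\in J$ and all nonzero $\sigma\in\Sigma(\alpha,\kappa)$;
- (c) $\kappa$ lies in no proper subspace spanned by some of the $\alpha_j$.

Let $\mathcal N\subset(E^*)^J=\operatorname{Hom}(E,\mathbb R^J)$ be the conormal space of $Z'$ at $\alpha$. Suppose that $(\alpha,\kappa')\in\Omega$, $t\in\ker\mathsf M(\alpha,\kappa')$ and $\sigma\in\Sigma(\alpha,\kappa')$. The rank of $\mathsf M(\cdot,\kappa')$ is constant on $Z'$ near $\alpha$, so $t$ extends to a smooth field of kernel vectors. Differentiating $\mathsf Mt=0$ along $Z'$ and applying $\sigma$ gives
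$$F_{t,\sigma}:=(t_j\,\sigma\alpha_j)_{j\in J}\in\mathcal N.$$

Fix a nonzero $\sigma\in\Sigma(\alpha,\kappa)$ and put $k=\dim\ker\sigma$. We estimate the kernel and the image of the evaluation map $\mathcal N\to\mathbb R^J$, $F\mapsto F\kappa$.

*The kernel.* For every $\kappa'\in\ker\sigma$ near $\kappa$, we have $\sigma\in\Sigma(\alpha,\kappa')$, and there is $t\neq0$ with $\sum t_j\alpha_j^2=\kappa'\odot v$. By (a), $v\ne0$. A nonzero product $\kappa'\odot v$ determines the line of $\kappa'$ up to two choices. Hence these products, and therefore these vectors $t$, span a space of dimension at least $k$. By (b), the map $t\mapsto F_{t,\sigma}$ has kernel $\mathbb R^I$. Every $F_{t,\sigma}$ vanishes on $\kappa$. So the kernel of evaluation has dimension at least $k-a$.

*The image.* Fix a nonzero $t\in\ker\mathsf M(\alpha,\kappa)$. By constancy of rank, $t$ and $\sigma$ extend smoothly to all $\kappa'\in E$ near $\kappa$. This gives $F(\kappa')\in\mathcal N$ with $F(\kappa')\kappa'=0$. Differentiating in a direction $\beta$ gives
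$$F_{t,\sigma}\beta=-(\partial_\beta F)\kappa\in\mathcal N\kappa.$$
Thus $\dim\mathcal N\kappa\ge\operatorname{rank}F_{t,\sigma}$. Since $\sum t_j\alpha_j^2=\kappa\odot v\ne0$, the span of the $\alpha_j$ with $t_j\ne0$ contains $\kappa$. By (c) this span is $E$. Those with $j\in J$ therefore span at least $n-d_0$ dimensions, so $\operatorname{rank}F_{t,\sigma}\ge n-d_0-k$.

Adding the two bounds gives $\operatorname{codim}Z=\dim\mathcal N\ge n-d_0-a\ge n-e$, a contradiction. ∎

**Lemma 7.** *Let $\alpha$ be irregular, and let $b$ be the codimension in $E$ of*
$$B(\alpha)=\{\beta:\operatorname{rk}(\alpha,\beta)=\operatorname{rk}\alpha\}.$$
*Then $b\ge2$. Moreover, some nonzero $\sigma$ of rank at most $2b$ satisfies $\sigma(\alpha_j,\alpha_j)=0$ for all $j$.*

*Proof.* Let $\kappa$ range over the open set where $\mathsf M(\alpha,\kappa)$ has largest rank. The spaces $\Sigma(\alpha,\kappa)$ are nonzero; let $\Sigma$ be their span. Every quadratic form in $\Sigma$ vanishes on $B(\alpha)$ and on the $\alpha_j$.

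If $b\le1$, the forms in $\Sigma$ have a common nonconstant factor. If this factor is quadratic, they are all proportional, and a nonzero form has an open set in its kernel. If it is linear, it vanishes on the kernel of every nonzero form in $\Sigma$, hence on an open set of $\kappa$. Both are impossible, so $b\geq2$.

Suppose $\dim\Sigma\le b$. Take a smooth local family $0\ne\sigma(\kappa)\in\Sigma(\alpha,\kappa)$. Differentiating $\sigma(\kappa)\kappa=0$ shows that the image of $\sigma(\kappa)$ lies in $\Sigma\kappa$. So $\sigma(\kappa)$ has rank at most $b$.

Suppose instead that $\dim\Sigma>b$. Let $\beta$ lie in a top stratum of $B(\alpha)$, with tangent space $T$ of codimension $b$. For each $\sigma\in\Sigma$, the functional $\sigma\beta$ annihilates $T$. Hence some nonzero $\sigma\in\Sigma$ has $\sigma\beta=0$. Differentiating $\sigma(\beta',\beta')=0$ twice along curves through $\beta$ in the stratum gives $\sigma|_T=0$. So $\sigma$ has rank at most $2b$. ∎

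**Proposition 8.** *Let $m=s+1$. The irregular $m$-tuples have codimension greater than $n$ in $E^m$.*

*Proof.* Some entry of an irregular $m$-tuple can be deleted without changing $\operatorname{rk}$. The remaining $s$-tuple $\alpha$ is irregular, which has codimension at least $n-1$ by Lemma 6. The deleted entry lies in $B(\alpha)$, which has codimension at least $2$ by Lemma 7. ∎

Case (B) needs a variant. Put $k_j=7-j$ for $1\le j\le6$. Given $\xi_1,\dots,\xi_5\in E$, define $\xi_6$ by
$$\sum_{j=1}^6k_j\xi_j=0. \tag{7}$$
Let $\mathcal C=\{c\in[-1,1]^6:c_1\cdots c_6\ne1\}$. For $c\in\mathcal C$, the cyclic system
$$\alpha_j=\xi_j+c_{j-1}\alpha_{j-1}\qquad(j\in\mathbb Z/6) \tag{8}$$
has a unique solution.

**Proposition 9.** *Let $n\ge48$ and $m=s+1$. The set of $(\xi_j)_{j\ne6}\in E^{m-1}$ for which $(\alpha_1,\dots,\alpha_6,\xi_7,\dots,\xi_m)$ is irregular for some $c\in\mathcal C$ has codimension greater than $n$.*

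*Proof.* Let $d$ be the dimension of $\operatorname{span}(\xi_1,\dots,\xi_5)=\operatorname{span}(\alpha_1,\dots,\alpha_6)$. The condition $d\le3$ has codimension $2(n-3)>n$. So assume $d\in\{4,5\}$.

We claim that $\alpha_1^2,\dots,\alpha_6^2$ span at least $d+1$ dimensions. By (7) and (8), with indices modulo 6,
$$\sum_{j=1}^6(k_j-k_{j+1}c_j)\alpha_j=0.$$
The first five coefficients are at least $1$. Choose a basis of the span among the $\alpha_j$. If the claim fails, each of the other $6-d$ vectors is a multiple of a basis vector. Then at least $2d-6\ge2$ basis vectors share their line with no other nonzero $\alpha_j$. Their coefficients in the relation must vanish, a contradiction.

*The case $d=4$.* This condition has codimension $n-4$. Fix $c$ and $\xi_1,\dots,\xi_5$. Apply Lemma 6 to five of the $\alpha_j$ with independent squares and to the $s-5$ variables $\xi_7,\dots,\xi_m$. Allowing for the six parameters $c$, the total codimension is at least $(n-4)+(n-11)-6>n$.

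*The case $d=5$.* The six squares are independent, and they remain so modulo $\kappa\odot E$ for generic $\kappa$. Hence some $\xi_p$ with $p\ge7$ can be deleted from an irregular tuple without changing $\operatorname{rk}$. The remaining $s$-tuple $\alpha'$ is irregular, and $\xi_p\in B(\alpha')$.

By Lemma 6, the tuples with $\operatorname{codim}B(\alpha')\ge18$ contribute a set of codimension at least $(n-11)+18-6=n+1$.

For the other tuples, Lemma 7 places the $s-6$ vectors $\xi_j$ with $j\ge7$, $j\ne p$, on a quadric of rank at most $34$. This condition does not involve $c$. Such quadrics form a projective variety of dimension $s_n-s_{n-34}-1$. So the codimension is at least $s_{n-34}-n-5$, which exceeds $n$ when $n\ge48$. ∎

## 4. Regular flat models

### 4.1. The phases

We choose closed one-forms $\xi_1,\dots,\xi_m$ on $M$. By Thom's jet transversality theorem, the differentials of generic functions avoid, at every point of $M$, any given $GL(n)$-invariant semialgebraic set of codimension greater than $n$.

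- **Case (A).** Let $m=s+1$. By Proposition 8 there are exact forms $\xi_j$ that form a regular tuple at every point.
- **Case (B).** Let $m=s+1$. Choose exact forms $\xi_j$, $j\ne6$, that avoid the set of Proposition 9 at every point. Define $\xi_6$ by (7).
- **Case (C).** Let $m=s$. On $\mathbb R^n/2\pi\mathbb Z^n$ take the forms $dx_i$ for $i<n$ and $dx_i+dx_j$ for $i<j<n$. They form a regular tuple, as one sees with $\kappa=dx_n$.

### 4.2. The chain

Let $\mathbb T^m=\mathbb R^m/2\pi\mathbb Z^m$. Define $f:\mathbb T^m\to\mathbb R^m$ by
$$f_j(\varphi)=\sin\varphi_{j-1}\quad(j\ge2),\qquad f_1(\varphi)=\begin{cases}0&\text{in cases (A), (C)},\\ \cos\varphi_6&\text{in case (B)}.\end{cases}$$
Let $W:\mathbb T^m\to\mathbb R^{m'}$ list those of the $2m$ functions $\cos\varphi_j,\sin\varphi_j$ that are not components of $f$. Then $m'=s+2$ in case (A), and $m'=s+1$ in cases (B) and (C). In every case
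$$q=n+r(M)+m'. \tag{9}$$

In cases (A) and (C) put $\Theta=\mathbb T^m$. In case (B) put
$$\Theta=\Big\{\theta\in\mathbb T^m:\ \sum_{j=1}^6k_j\theta_j\equiv\pi/4 \pmod{2\pi}\Big\}.$$

**Lemma 10.** *The equation $\varphi=\theta+f(\varphi)$ has a unique solution $\varphi(\theta)$. For $\theta\in\Theta$ the matrix $I-f'(\varphi(\theta))$ is invertible. In particular, $\varphi(\theta)$ is smooth near $\Theta$.*

*Proof.* In cases (A) and (C) the system is triangular.

In case (B), put $c_j=\cos\varphi_j$ for $j\le5$ and $c_6=-\sin\varphi_6$. Successive substitution reduces the system to one equation $\varphi_1-H(\varphi_1)=\theta_1$. Here $H$ is analytic and periodic, and $H'=c_1\cdots c_6\le1$. So the left side is a strictly increasing bijection of $\mathbb R$ that commutes with translation by $2\pi$. This gives existence and uniqueness.

We have $\det(I-f')=1-c_1\cdots c_6$. If this vanishes, then all $|c_j|=1$, so $f_1=\dots=f_6=0$. Then $\theta_j=\varphi_j\in\frac\pi2\mathbb Z$ for $j\le6$, which is impossible on $\Theta$. ∎

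Let $L$ be a large integer. Put $\eta_j=L^j\xi_j$, except that $\eta_j=\xi_j$ for $j\le6$ in case (B). For $(x,\theta)\in M\times\Theta$ define a tuple of covectors by
$$\alpha(x,\theta)=\big(I-f'(\varphi(\theta))\big)^{-1}\eta(x).$$

In case (B), the first six entries solve (8), with $c$ in a compact subset of $\mathcal C$ that is independent of $L$. In cases (A) and (C), $\alpha_1=\eta_1$. All other entries satisfy $\alpha_j=L^j\xi_j+\cos\varphi_{j-1}\,\alpha_{j-1}$. For these entries, $L^{-j}\alpha_j\to\xi_j$ uniformly as $L\to\infty$.

By §4.1, openness of regularity and compactness, we can fix $L$ so that
$$\alpha(x,\theta)\text{ is regular for all }(x,\theta)\in M\times\Theta. \tag{10}$$

### 4.3. The models

For small $\tau\ge0$ define
$$h=g-\tau^2\sum_j\eta_j^2,\qquad\Gamma_{jl}=h^{-1}(\eta_j,\eta_l),\qquad B(x)=(I+\tau^2\Gamma(x))^{-1/2}.$$
By Lemma 10, the implicit function theorem and compactness, the equation
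$$\varphi=\theta+B(x)f(\varphi)$$
has a unique solution $\varphi_\tau(x,\theta)$ near $\varphi(\theta)$, for small $\tau$ and $\theta$ near $\Theta$. It is smooth in $(\tau,x,\theta)$. Put
$$b=Bf(\varphi_\tau),\qquad V=-\tau\sum_jb_j\eta_j^\sharp,\qquad U(x,\theta)=\big(V,\,W(\varphi_\tau)\big)\in T_xM\oplus\mathbb R^{m'},$$
where $\sharp$ refers to $h$. Give $T_xM\oplus\mathbb R^{m'}$ the sum of $h_x$ and the Euclidean metric.

For $(x,\theta)\in M\times\Theta$, define the **model**
$$F_{x,\theta}:T_xM\to T_xM\oplus\mathbb R^{m'},\qquad F_{x,\theta}(X)=(X,0)+U\big(x,\theta+\tau\eta(X)\big).$$
The point $\theta+\tau\eta(X)$ stays in $\Theta$; in case (B) this follows from (7).

**Proposition 11.** *For all small $\tau>0$, every $F_{x,\theta}$ induces the constant metric $g_x$ and is regular at every point. Its differential is within $C\tau$ of the inclusion $X\mapsto(X,0)$, with $C$ independent of $\tau$.*

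*Proof.* Let $D$ denote differentiation in $X$, with $x$ fixed, and write $\varphi=\varphi_\tau$. Then $D\varphi=\tau\eta+Db$. Apart from a possible zero entry, $(f,W)$ lists all the $\cos\varphi_j$ and $\sin\varphi_j$. Hence
$$DW^2=\sum_j D\varphi_j^2-\sum_j Df_j^2=\tau^2\sum_j\eta_j^2+2\tau\sum_j\eta_j\odot Db_j+\sum_j Db_j^2-\sum_j Df_j^2.$$
The component $X+V$ induces
$$h-2\tau\sum_j\eta_j\odot Db_j+\tau^2\sum_{j,l}\Gamma_{jl}\,Db_j\odot Db_l.$$
Since $b=Bf$ and $B(I+\tau^2\Gamma)B=I$, these two expressions add up to $h+\tau^2\sum\eta_j^2=g_x$.

The induced metric is constant, so $D^2F$ is normal and equals the second fundamental form. For $\sigma\in S^2T_xM$, let $D^2_\sigma$ denote the Hessian contracted with $\sigma$. Since $D^2\varphi=D^2b$,
$$|D^2_\sigma W|^2=\sum_j\sigma(D\varphi_j,D\varphi_j)^2+|D^2_\sigma b|^2-|D^2_\sigma f|^2,$$
$$|D^2_\sigma V|_h^2=\tau^2\langle\Gamma D^2_\sigma b,D^2_\sigma b\rangle.$$
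The same cancellation gives
$$|\mathrm{II}_F(\sigma)|^2=\sum_j\sigma(D\varphi_j,D\varphi_j)^2. \tag{11}$$

As $\tau\to0$, the tuple $\tau^{-1}D\varphi=(I-Bf'(\varphi_\tau))^{-1}\eta$ converges to $\alpha$ uniformly on $M\times\Theta$. By (10) it is regular for small $\tau>0$. So at each point the forms $D\varphi_j^2$ span the quadratic forms on some hyperplane $P$. By (11), $\mathrm{II}_F$ is injective on $S^2P$.

The last assertion holds because $D=\tau\sum\eta_j\partial_{\theta_j}$ on functions of $\theta$. ∎

## 5. Proof of Theorem 1

We use the Nash–Kuiper theorem [Na54, Ku] in the following form. If $q>n$, every smooth embedding $u:M\to\mathbb R^q$ with $du^2<h$ is a uniform limit of $C^1$ embeddings that induce $h$. Smoothing these in $C^1$ gives smooth embeddings $y_0$, arbitrarily $C^0$-close to $u$, with $dy_0^2$ arbitrarily $C^0$-close to $h$.

Let $u$ be a smooth embedding with $du^2<g$; one exists by scaling. If $n\ge3$, then $q\ge2n+1$, so $u$ can be taken arbitrarily close to a given strictly short map. The order of the following choices matters.

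**Step 1: fix the models.** Fix $\tau>0$ so small that Proposition 11 holds with $C\tau\le1/100$, that $du^2<h$, and that $h\ge\frac34g$.

Consider the maps $A\circ F_{x,\theta}$, where $(x,\theta)\in M\times\Theta$ and $A:T_xM\oplus\mathbb R^{m'}\to\mathbb R^q$ is a linear isometric injection. Their jets of order $1201$ at $X=0$ form a compact set of regular jets. Hence there are $\Lambda$ and $\gamma_0>0$ such that every jet within $\gamma_0$ of this set satisfies the derivative bound and the $\Lambda$-regularity condition of Theorem 3.

Fix $\varepsilon\le1/100$. Let $\gamma$ be the constant given by Theorem 3 for $\Lambda$ and $\varepsilon$.

**Step 2: fix the Nash–Kuiper map.** Choose a smooth embedding $y_0$ close to $u$ with $|dy_0^2-h|_g\le\gamma_1$, where $\gamma_1$ is small compared with $\gamma_0$ and $\gamma$. We need no control of the higher derivatives of $y_0$.

The normal bundle of $y_0$ has $m'$ smooth orthonormal sections $\nu_1,\dots,\nu_{m'}$. To see this for $n\ge3$, let $E_0$ be as in the definition of $r(M)$. By (9), the normal bundle and $E_0\oplus\mathbb R^{m'}$ have the same rank, which exceeds $n$, and they are stably isomorphic. Over an $n$-dimensional complex, stably isomorphic bundles of equal rank greater than $n$ are isomorphic. For $n=2$, an embedded torus in $\mathbb R^4$ has zero normal Euler class, so its normal bundle is trivial.

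Define
$$A_x:T_xM\oplus\mathbb R^{m'}\to\mathbb R^q,\qquad A_x(X,w)=dy_0(X)+\sum_a w_a\nu_a(x).$$
This map is within $C\gamma_1$ of a linear isometric injection.

**Step 3: choose the scale.** Write $\eta_j=d\psi_j$. In case (B), normalize the primitives so that $\sum_{j\le6}k_j\psi_j=0$. In case (C), the $\psi_j$ are defined modulo $2\pi$, and we require $\mu\tau$ to be an integer. Fix $\theta^0\in\Theta$ and put
$$\theta(x)=\theta^0+\mu\tau\psi(x)\in\Theta,\qquad y(x)=\mu\,y_0(x)+A_x\,U(x,\theta(x)).$$

In any chart of the fixed atlas, Taylor's formula gives
$$y(x+X/\mu)-\mu y_0(x)=A_xF_{x,\theta(x)}(X)+R_{x,\mu}(X),\qquad\|R_{x,\mu}\|_{C^{1201}(|X|\le1)}\le C'/\mu.$$
The constant $C'$ depends on $y_0$ and the $\nu_a$, but not on $x$ or $\mu$. In the coordinate $X$, the metric $G=\mu^2g$ tends to the constant metric $g_x$ in every $C^k$, uniformly in $x$.

By Proposition 11 and Steps 1 and 2, the map $y$ therefore satisfies all hypotheses of Theorem 3 once $\mu$ is large. This is where we use that $\gamma$ is independent of $\mu$.

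Let $\tilde y$ and $t$ be given by Theorem 3, and put $Y=\tilde y/\mu$. Then $Y$ is smooth and $dY^2=g$.

**Step 4: injectivity.** For large $\mu$, Theorem 3 and the last assertion of Proposition 11 give
$$\sup|Y-ty_0|\le C''/\mu,\qquad\sup|dY-t\,dy_0|_g\le1/8.$$
Since $dy_0^2$ is close to $h\ge\frac34g$, there is $\varrho>0$, independent of $\mu$, such that
$$|y_0(x)-y_0(x')|\ge\tfrac12\operatorname{dist}(x,x')\qquad\text{whenever }\operatorname{dist}(x,x')\le\varrho.$$
Since $t>1/2$, such pairs satisfy $|Y(x)-Y(x')|\ge\frac18\operatorname{dist}(x,x')$.

On pairs at distance at least $\varrho$, the quantity $|y_0(x)-y_0(x')|$ has a positive lower bound independent of $\mu$. So $Y$ separates these pairs too when $\mu$ is large. Thus $Y$ is a smooth isometric embedding.

Finally, $Y$ is as close to $u$ as we wish if $\varepsilon$ is small, $y_0$ is close to $u$, and $\mu$ is large. This proves Theorem 1. ∎
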